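\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\Flat}{\mathrm{Flat}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\GGG}{\mathcal{G}}
\newcommand{\PPP}{\mathcal{P}}
\newcommand{\UUU}{\mathcal{U}}
\newcommand{\KKK}{\mathcal{K}}
\newcommand{\LLL}{\mathcal{L}}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\epsilon}
\newcommand{\dK}{d_{\mathrm{K}}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}

\begin{document}
\title[Finiteness of equilibrium states]{Finiteness of equilibrium states for analytic geodesic flows in nonpositive curvature}
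\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe equilibrium states for the geodesic flow of a closed real-analytic manifold of nonpositive curvature when the singular set is allowed to carry full pressure. If the fundamental group is hyperbolic, the number of ergodic equilibrium states is bounded by a constant depending only on the metric. This holds for all H\"older potentials and all multiples of the geometric potential. Each state is determined by its support, and the supports come from one finite list. For an arbitrary fundamental group, we obtain finiteness whenever the geodesics lying in flat planes do not carry full pressure. With no pressure hypothesis, at most countably many ergodic equilibrium states are not carried by flat planes.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about equilibrium states for geodesic flows in nonpositive curvature, in the regime where uniqueness breaks down. In negative curvature a H\"older potential has exactly one equilibrium state. Once zero curvature is allowed, further states can appear on the singular set, and one would like to know how many there are and where they live.

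For rank 1 manifolds, Knieper \cite{Kn} proved that the measure of maximal entropy is unique. Burns, Climenhaga, Fisher and Thompson \cite{BCFT} used the nonuniform specification theory of \cite{CT} to prove uniqueness for H\"older potentials and for multiples of the geometric potential, assuming the pressure gap $P(\Sing,\ph)<P(\ph)$. Lima and Poletti \cite{LP} gave another proof by symbolic dynamics. These arguments concern hyperbolic measures. A measure on the singular set has zero Lyapunov exponents transverse to the flow, so they do not apply to it. On a surface the singular set has zero entropy; see \cite{BBFS} for the resulting phase transition. In higher dimensions it can have positive entropy and uncountably many ergodic measures, even for analytic metrics.

Throughout, $M$ is a closed connected real-analytic Riemannian manifold of nonpositive sectional curvature, $X$ is its universal cover, $\Gamma$ is the deck group, and $(f_t)$ is the geodesic flow on $T^1M$. The \emph{singular set} $\Sing$ consists of the vectors whose geodesic has a nonzero parallel orthogonal Jacobi field. It contains the compact invariant set
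\[
\Flat=\{v\in T^1M:\text{the lifts of $\gamma_v$ lie in totally geodesic flat planes of }X\}.
\]
This set is empty exactly when $\Gamma$ is Gromov hyperbolic \cite[III.H.1.5]{BH}. We call an invariant measure $\mu$ \emph{non-flat} if $\mu(\Flat)=0$. A potential is \emph{admissible} if it has the form $\ph_0+q\ph^u$, where $\ph_0$ is H\"older, $q\in\RR$, and $\ph^u$ is the geometric potential.

Our first result has no hypothesis on pressure.

\begin{thmx}\label{t.hyp}
Suppose that $\Gamma$ is Gromov hyperbolic. Then there are finitely many compact invariant sets $\Lambda_1,\dots,\Lambda_N\subset T^1M$, each the closure of a union of closed orbits, with the following property. For every admissible $\ph$, every ergodic equilibrium state of $\ph$ has support equal to some $\Lambda_j$, and no two have the same support. In particular $\ph$ has at most $N$ ergodic equilibrium states.
\end{thmx}

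The sets $\Lambda_j$ play the part of the basic sets of an Axiom A flow, except that they need not be disjoint. The number $N$ cannot be bounded in terms of the dimension; see \S\ref{s.examples}.

Theorem \ref{t.hyp} is a case of a statement that holds for every $M$, and also for the restriction of the flow to an invariant analytic set. By an \emph{analytic set} we mean the common zero set of a family of real-analytic functions on $T^1M$. Both $T^1M$ and $\Sing$ are analytic sets. If $Z$ is a nonempty invariant analytic set, an \emph{equilibrium state on $Z$} maximizes $h_\mu+\int\ph\,d\mu$ among the invariant probability measures carried by $Z$, and $P(Z,\ph)$ is the maximum. Let $\LLL(Z)$ be the family of supports of non-flat ergodic equilibrium states on $Z$, as $\ph$ ranges over \emph{all} admissible potentials.

\begin{thmx}\label{t.main}
Let $Z\subset T^1M$ be a nonempty invariant analytic set.
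\begin{enumerate}[label=\textup{(\alph*)}]
\item Two non-flat ergodic equilibrium states on $Z$ for the same admissible potential are equal if they have the same support.
\item For every open set $O\supset\Flat$, all but finitely many members of $\LLL(Z)$ are contained in $O$. In particular $\LLL(Z)$ is countable.
\item Each member of $\LLL(Z)$ is the closure of a union of closed orbits that lie outside $\Flat$.
\end{enumerate}
\end{thmx}

Thus, as far as finiteness is concerned, $\Sing$ can be replaced by $\Flat$ in the pressure gap. We say that $\Flat$ is \emph{isolated} if it has a neighborhood containing no complete orbit outside $\Flat$. We set $P(\emptyset,\ph)=-\infty$.

\begin{thmx}\label{t.gap}
If $\ph$ is admissible and $P(\Flat,\ph)<P(\ph)$, then $\ph$ has finitely many ergodic equilibrium states. If $\Flat$ is isolated, then the number of non-flat ergodic equilibrium states of any admissible potential is bounded by a constant depending only on $M$.
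\end{thmx}

On an analytic rank 1 surface, the singular set is a finite union of closed orbits \cite[\S10.1]{BCFT}. Taking $Z=\Sing$ gives a counterpart in every dimension.

\begin{thmx}\label{t.sing}
Suppose that $\Flat$ is isolated. Then the flow on $\Sing$ has finitely many non-flat ergodic measures of maximal entropy. If $\Sing$ has zero topological entropy, then finitely many closed orbits carry all the non-flat invariant measures on $\Sing$.
\end{thmx}

These results stop short of a full classification. Analyticity is used throughout, and nothing is proved for general smooth metrics. We do not classify equilibrium states carried by $\Flat$, which can come in continuous families. When $\Flat$ is not isolated and carries full pressure, we obtain only countability of the non-flat states.

The proof has three steps. First, we cut $Z$ into finitely many invariant analytic strata, on each of which a tangent parallel Jacobi field integrates to a flat plane. Away from $\Flat$, geodesics \emph{in the same stratum} then approach each other exponentially, and this gives the Bowen property. The use of analytic stratifications to produce flats goes back to Bangert and Schroeder \cite{BS}. Liu and Liu \cite{LL} use an analytic description of $\Sing$ to prove ergodicity of Liouville measure.

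Second, we must glue orbit segments without leaving an analytic set, which may be singular. We attach to each orbit segment a linear map on a finite homology group, in the manner of the Conley index \cite{Con,Szy}. Segments can be glued if the product of their maps is nonzero. As in Weiss's description of sofic shifts by finite semigroups \cite{Wei}, this leaves only finitely many classes.

Third, we show that two equilibrium states in the same class coincide, because switching between them at random times would create pressure. This step is related to the proof of the pressure gap in \cite[\S8]{BCFT} and to the growth gap argument of Dal'bo, Otal and Peign\'e \cite{DOP}. It uses neither a pressure gap nor a Markov coding.

The paper is organized as follows. Background is in \S\ref{s.prelim}. The strata are built in \S\ref{s.strata}, and the Bowen property is proved in \S\ref{s.bowen}. The second and third steps occupy \S\ref{s.spec} and \S\ref{s.pressure}. We deduce Theorems \ref{t.hyp}--\ref{t.sing} in \S\ref{s.proofs} and give examples in \S\ref{s.examples}.

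\section{Preliminaries}\label{s.prelim}

Multiplying the metric by a constant rescales time and does not affect our theorems. We therefore assume that the injectivity radius of $M$ exceeds $100$. The letter $C$ denotes a constant whose value may change from line to line.

\subsection{Pressure and entropy}

Bowen balls and separated sets are taken in the metric $\dK(v,w)=\max_{0\le t\le1}d(\gamma_v(t),\gamma_w(t))$. By the variational principle, the sums of $\exp\int_0^T\ph(f_tv)\,dt$ over $(T,1)$-separated subsets of $Z$ grow at exponential rate at most $P(Z,\ph)$. The entropy map is upper semicontinuous \cite[Proposition 3.3]{Kn}, so the equilibrium states on $Z$ form a nonempty compact set.

We use the Brin--Katok theorem \cite{BK} in the following form. Let $\mu$ be ergodic and $\eta>0$. Then there are $\delta,T_0>0$ and a set of measure at least $1-\eta$ on which $\mu(B_T(v,\delta))\le e^{-T(h_\mu-\eta)}$ for all $T\ge T_0$.

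Shannon entropy of a discrete random variable is written $\HH$. We need a version of Fano's inequality.

\begin{lem}\label{l.fano}
Let $\xi\ge0$ be an integer random variable and let $\hat\xi$ be a function of a discrete random variable $Y$. If $\PP(|\xi-\hat\xi|>R)\le\delta$, then
\[
\HH(\xi\mid Y)\le\log(2R+1)+\delta\log(1+\EE\xi)+2.
\]
\end{lem}
\begin{proof}
Let $\delta'$ be the probability of the event $|\xi-\hat\xi|>R$. Revealing whether it occurs costs at most $\log2$. If it does not, at most $2R+1$ values remain possible. If it does, $\xi$ has conditional mean at most $\EE\xi/\delta'$, hence entropy at most $1+\log(1+\EE\xi/\delta')$. Finally $\delta'\log(e/\delta')\le1$.
\end{proof}

\subsection{Geometry}

We refer to \cite{Bal,BH} for the standard facts. Let $\GGG$ be the analytic manifold of oriented unparametrized geodesics of $X$. Its tangent space at a geodesic is the space of orthogonal Jacobi fields. An invariant set $V\subset T^1M$ determines a $\Gamma$-invariant set $\widetilde V\subset\GGG$.

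The \emph{foot} of $x\in X$ on $e\in\GGG$ is the nearest point of $e$. It is $1$-Lipschitz in $x$, and $d(x,e)^2$ is analytic in $(x,e)$. If $c$ is a geodesic, then $t\mapsto d(c(t),e)$ is convex. Parametrized geodesics have unit speed unless we say otherwise.

\begin{lem}\label{l.strip}
Let $c$ be a geodesic of $X$ that lies in no flat plane, and let $\sigma$ be a geodesic of any constant speed. If $d(c(t),\sigma(t))$ is constant on a nondegenerate interval, then $\sigma(t)=c(t+a)$ for some $a$.
\end{lem}
\begin{proof}
The squared distance is analytic, so it is constant on $\RR$. By the flat strip theorem, either $\sigma$ is a time shift of $c$ or the two bound a flat strip. A strip lies in a surface $\exp_x(\Pi)$, with $\Pi\subset T_xX$ a plane. The curvature and second fundamental form of this surface are analytic and vanish on an open set. The surface would thus be a flat plane containing $c$.
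\end{proof}

Suppose that $d(c(t),e)\le2$ on an interval $J$ of length at least $10$. If $s,t\in J$ and $t\ge s+10$, then $c(s)$ and $c(t)$ have different feet on $e$. By continuity, the order of the feet does not depend on $s,t$. We say that \emph{$e$ follows $c$ on $J$} if the distance bound holds and the foot of $c(s)$ comes first.

Let $\PPP_v\subset v^\perp$ be the space of initial values of parallel orthogonal Jacobi fields along $\gamma_v$. We also regard it as a space of Jacobi fields, hence as a subspace of $T_vT^1M$. Since
\begin{equation}\label{e.convex}
\langle J,J'\rangle'=\|J'\|^2-\langle R(J,\dot\gamma)\dot\gamma,J\rangle\ge\|J'\|^2,
\end{equation}
a Jacobi field for which $\langle J,J'\rangle$ is constant on an interval is parallel there. By analyticity it is then parallel everywhere.

Let $\UUU_v\ge0$ be the second fundamental form of the unstable horosphere. It is continuous in $v$, and unstable Jacobi fields satisfy $J'=\UUU J$. An unstable field with $J'(0)=0$ has constant norm for $t\le0$, so
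\begin{equation}\label{e.kernel}
\ker\UUU_v=\PPP_v.
\end{equation}
The integrals of $\ph^u$ and of $-\tr\UUU$ along orbit segments differ by a uniformly bounded amount \cite[\S7.2]{BCFT}. We may therefore take $\ph^u=-\tr\UUU$.

\subsection{Analytic sets}

We use three classical facts. The ring of real-analytic functions on a compact analytic manifold is Noetherian \cite{Fri}, so a decreasing sequence of analytic sets is eventually constant. Global analytic vector fields span every tangent space \cite{Gra}. A pair of compact semianalytic sets is homeomorphic to a pair of finite simplicial complexes \cite{Loj}.

\section{Strata for geodesic flow}\label{s.strata}

For an invariant submanifold $S\subset T^1M$ and $v\in S$, let $E_v\subset T_vS$ be the subspace given by orthogonal Jacobi fields. It is the tangent space of $\widetilde S$ at a lift of $\gamma_v$.

\begin{prop}\label{p.strata}
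For every invariant analytic set $Z$ there are invariant analytic sets $Z=V_0\supset V_1\supset\dots\supset V_r=\emptyset$ such that each $S_i=V_i\setminus V_{i+1}$ has the following properties.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $S_i$ is an analytic submanifold on which $\dim\PPP_v$ is constant.
\item If $v\in S_i\setminus\Flat$, then $E_v\cap\PPP_v=0$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $V$ be a nonempty invariant analytic set, and let $\mathfrak I$ be the ideal of analytic functions vanishing on it. For $v\in V$ put $\mathcal T_v=\bigcap_{F\in\mathfrak I}\ker dF_v$, and
\[
d_1(v)=\dim\mathcal T_v,\qquad d_2(v)=\dim\PPP_v,\qquad d_3(v)=\dim(\mathcal T_v\cap\PPP_v).
\]
These functions are flow invariant. By analyticity, $\PPP_v$ is the common kernel on $v^\perp$ of the maps $w\mapsto(\nabla_v^kR)(w,v)v$, $k\ge0$. So each of the three spaces is the common kernel of a family of analytic bundle maps, and each set $\{d_j\ge m\}$ is analytic, being defined by the vanishing of minors. The same observation shows that $\Sing$ is analytic.

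Let $(m_1,m_2,m_3)$ be the lexicographically least value of $(d_1,d_2,d_3)$ on $V$, and let $S$ be the set where it is attained. Then $V'=V\setminus S=\bigcup_j\{d_j>m_j\}$ is a proper invariant analytic subset. If $S$ satisfies (1) and (2), we can repeat the construction with $V'$, and the process stops by the Noetherian property.

To see that $S$ is a manifold we use an argument of Whitney \cite{Whi}. Fix $v\in S$ and let $l$ be the codimension of $\mathcal T_v$. Choose $F_1,\dots,F_l\in\mathfrak I$ with independent differentials at $v$. Near $v$ their zero set is a manifold $S^*\supset V$. Given analytic vector fields $Y_0,\dots,Y_l$, define a vector field $Y$ by
\[
YF_0=\det(Y_jF_i)_{0\le i,j\le l}\quad\text{for every function }F_0.
\]
These fields are tangent to $S^*$ and span $T_vS^*$. They preserve $\mathfrak I$, because the differentials of $\mathfrak I$ have rank at most $l$ at every point of $V$. Hence the restriction to $S^*$ of any $F\in\mathfrak I$ vanishes to infinite order at $v$. It follows that $S=V=S^*$ near $v$, with $T_vS=\mathcal T_v$. This gives (1).

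The spaces $\mathcal T_v\cap\PPP_v$ have constant dimension on $S$, and are locally the kernels of finitely many analytic maps. They therefore form an analytic subbundle of $TS$. Suppose it is nonzero, and let $v(s)$ be an integral curve of a nonvanishing local section, with $v(0)=v$. All Jacobi fields of this variation are parallel and orthogonal. For small $s\ne0$ the lifts of $\gamma_{v(s)}$ and $\gamma_v$ are thus distinct geodesics at bounded, hence constant, distance. Lemma \ref{l.strip} gives $v\in\Flat$, which proves (2).
\end{proof}

From now on $Z$ and its strata are fixed. An ergodic measure $\mu$ on $Z$ gives full measure to exactly one $S_i$. The index $i$ is the largest for which $\supp\mu\subset V_i$, so it depends only on the support. When $i$ is fixed we write $V=V_i$ and $S=S_i$. Note that $S$ is open in $V$.

We measure hyperbolicity inside $S$ by the quadratic form $Q_v(J)=\langle J(0),J'(0)\rangle$ on $E_v$, following Lewowicz \cite{Lew}.

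\begin{lem}\label{l.nondeg}
If $\mu$ is a non-flat invariant probability measure with $\mu(S)=1$, then $Q_v$ is nondegenerate for $\mu$-a.e.\ $v$.
\end{lem}
\begin{proof}
Let $u(v)$ be the positive index of $Q_v$ and $z(v)$ its nullity. For $v\in S\setminus\Flat$ and $0\ne J\in E_v$, \eqref{e.convex} and Proposition \ref{p.strata} give $Q_{f_1v}(df_1J)>Q_v(J)$. Apply this on a subspace of dimension $u(v)+z(v)$ where $Q_v\ge0$. We get $u(f_1v)\ge u(v)+z(v)$, and integrating gives $\int z\,d\mu=0$.
\end{proof}

\section{The Bowen property inside a stratum}\label{s.bowen}

Fix a compact set $K\subset S\setminus\Flat$. We use the same letter for its lift to $T^1X$.

\subsection{H\"older potentials}

\begin{lem}\label{l.contract}
There is $\lambda\in(0,1)$ with the following property. If $\dot c(0)\in K$ and $e\in\widetilde V$ follows $c$ on $[-5,5]$, then $D(t)=d(c(t),e)$ satisfies $D(0)\le\lambda\max\{D(-5),D(5)\}$.
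\end{lem}
\begin{proof}
Otherwise there are $c_k,e_k$ such that $M_k=\max\{D_k(-5),D_k(5)\}$ is positive and $D_k(0)/M_k\to1$. After translating by $\Gamma$ and passing to a subsequence, we have $c_k\to c$, $e_k\to e$ and $M_k\to M_\infty$.

Suppose $M_\infty>0$. By convexity, $d(c(t),e)=M_\infty$ on $[-5,5]$. Let $\sigma$ be the constant speed parametrization of $e$ for which $\sigma(\pm5)$ are the feet of $c(\pm5)$. Then $d(c(t),\sigma(t))=M_\infty$ on $[-5,5]$. By Lemma \ref{l.strip}, $e$ and $c$ have the same image, which is absurd.

So $M_\infty=0$, and $e=c$ as oriented geodesics. Hence $e_k\in\widetilde S$ for large $k$. In a chart of the manifold $\widetilde S$, let $\delta_k$ be the distance from $c_k$ to $e_k$. A subsequence of the normalized chords converges to some nonzero $J\in E_{\dot c(0)}$, and $D_k/\delta_k\to\|J\|$ on $[-5,5]$. The convex function $\|J\|$ attains its maximum over $[-5,5]$ at $0$, so it is constant there. Thus $J$ is parallel, contrary to Proposition \ref{p.strata}.
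\end{proof}

Given $v$, let $\ell(s,t)$ be the Lebesgue measure of $\{r\in[s,t]:f_rv\in K\}$. Fix $\theta,C_0>0$. An orbit segment $(v,T)$ is \emph{good} if
\[
\ell(0,t)\ge\theta t-C_0\quad\text{and}\quad\ell(T-t,T)\ge\theta t-C_0\qquad\text{for }0\le t\le T.
\]

\begin{prop}\label{p.bowen}
There are $a,C>0$ such that the following holds. Let $(v,T)$ be good, let $c$ be a lift of $\gamma_v$, and let $e\in\widetilde V$ follow $c$ on $[-10,T+10]$. Then $e$ has a parametrization such that
\begin{equation}\label{e.exp}
\dK(\dot c(t),\dot e(t))\le C\omega(t),\qquad\omega(t):=e^{-at}+e^{-a(T-t)},\quad0\le t\le T.
\end{equation}
For each admissible $\ph$ there is also $C_\ph$, independent of $v,T,e$, such that
\begin{equation}\label{e.bowen}
\int_0^T|\ph(\dot c(t))-\ph(\dot e(t))|\,dt\le C_\ph.
\end{equation}
\end{prop}
\begin{proof}[Proof of \eqref{e.exp}]
Let $t_*$ minimize $D(t)=d(c(t),e)$ on $[0,T]$. Then $D$ is nonincreasing on $[0,t_*]$. By Lemma \ref{l.contract}, $D(r)\le\lambda D(r-5)$ whenever $r\in[5,t_*-5]$ and $f_rv\in K$. For $t\le t_*$, the interval $[5,t-5]$ contains at least $\ell(0,t)/5-2$ such times spaced at least $5$ apart. Hence
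\[
D(t)\le2\lambda^{\ell(0,t)/5-2}\le Ce^{-at}.
\]
In the same way $D(t)\le Ce^{-a(T-t)}$ for $t\ge t_*$.

Write the foot of $c(t)$ as $e(s(t))$, with the parametrization chosen so that $s(t_*)=t_*$. Then
\[
|t-t_*|-D(t)-D(t_*)\le|s(t)-t_*|\le|t-t_*|.
\]
Suppose the left side is positive. It stays positive as $t$ moves away from $t_*$, because $D$ is $1$-Lipschitz. Since $e$ follows $c$, the numbers $s(t)-t_*$ and $t-t_*$ then have the same sign, and $|s(t)-t|\le2D(t)$. If the left side is not positive, then $|s(t)-t|\le2|t-t_*|\le4D(t)$. In both cases $d(c(t),e(t))\le5D(t)$ on $[0,T]$, which gives \eqref{e.exp}.
\end{proof}

For H\"older $\ph$, \eqref{e.bowen} is immediate from \eqref{e.exp}. It remains to treat $\ph^u$.

\subsection{The geometric potential}

The Riccati estimates of \cite[\S7.2]{BCFT} need $\UUU$ to be positive definite some of the time, and this never happens on $\Sing$. We use instead that the parallel fields drop out of the comparison.

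\begin{proof}[Proof of \eqref{e.bowen} for $\ph^u$]
Choose parallel orthonormal frames of the normal bundles of $c$ and $e$ that are $C\omega(T/2)$-close at time $T/2$. The surface ruled by the segments $[c(r),e(r)]$, for $r$ between $t$ and $T/2$, has area at most $C|\int_t^{T/2}\omega|\le C\omega(t)$. Since curvature is bounded, the frames are $C\omega(t)$-close at time $t$.

In these frames let $\KKK(t)$ and $\UUU(t)$ be the matrices of $R(\cdot,\dot c)\dot c$ and $\UUU_{\dot c(t)}$. Let $\Pi$ be the orthogonal projection onto $\PPP_{\dot c(t)}$, which is a constant matrix. Let $Y$ be an invertible solution of $Y'=\UUU Y$, and put $F(s,t)=Y(s)Y(t)^{-1}$ for $s\le t$. Bars denote the same objects for $e$. We have $\|\KKK-\bar\KKK\|\le C\omega$, and $\|F\|,\|\bar F\|\le1$.

Let $K_1\subset S$ be a compact neighborhood of $K$ in $V$. By \eqref{e.kernel} and the constancy of $\dim\PPP_w$ on $S$, there is $b\in(0,a]$ such that $\UUU_w\ge b$ on $\PPP_w^\perp$ for all $w\in K_1$. By \eqref{e.exp}, $\dot c(r)\in K$ implies $\dot e(r)\in K_1$, unless $r$ is within a bounded distance of $0$ or $T$. Now $F$ is the identity on the image of $\Pi$ and preserves its orthogonal complement, and similarly for $\bar F$. Therefore
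\begin{equation}\label{e.F}
\|F(s,t)-\Pi\|+\|\bar F(s,t)-\bar\Pi\|\le Ce^{-b\ell(s,t)}.
\end{equation}

Put $\Delta=\UUU-\bar\UUU$. The Riccati equation $\UUU'+\UUU^2+\KKK=0$ and its barred version give $(Y^*\Delta\bar Y)'=-Y^*(\KKK-\bar\KKK)\bar Y$. Integrating,
\[
\Delta(t)=F(0,t)^*\Delta(0)\bar F(0,t)-\int_0^tF(s,t)^*(\KKK-\bar\KKK)(s)\bar F(s,t)\,ds.
\]
We have $\Pi\UUU=\Pi\KKK=0$ and $\bar\UUU\bar\Pi=\bar\KKK\bar\Pi=0$. Hence $\Pi\Delta\bar\Pi=\Pi(\KKK-\bar\KKK)\bar\Pi=0$, and \eqref{e.F} yields
\[
\|\Delta(t)\|\le Ce^{-b\ell(0,t)}+C\int_0^t\omega(s)e^{-b\ell(s,t)}\,ds.
\]
Since $as+b\ell(s,t)\ge b\ell(0,t)$, this is at most $C(1+t)e^{-b\theta t}+Ce^{-a(T-t)}$. The integral of this bound over $[0,T]$ is bounded independently of $T$.
\end{proof}

\section{Specification inside an analytic set}\label{s.spec}

Proposition \ref{p.bowen} applies only if the shadowing geodesic lies in $\widetilde V$. In this section we produce such geodesics.

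\subsection{Boxes}

Let $c_0$ be a geodesic of $X$ lying in no flat plane. Put $p=c_0(0)$ and $p^\pm=c_0(\pm10)$. The \emph{box} defined by $c_0$ is the compact set
\[
B=\{e\in\GGG:d(p^\pm,e)\le1,\text{ and the foot of $p^-$ precedes the foot of }p^+\}.
\]
Unless stated otherwise, we parametrize a geodesic in $B$ so that the foot of $p$ is at time $0$.

\begin{lem}\label{l.strict}
There is $\eps\in(0,\frac1{10})$ such that for $s=\pm10$, every $R\ge1$ and every $e\in\GGG$,
\[
d(c_0(s-1),e),\ d(c_0(s+1),e)\le R+3\eps\quad\Longrightarrow\quad d(c_0(s),e)<R.
\]
\end{lem}
\begin{proof}
Suppose that this fails for $\eps_k\to0$, $R_k$ and $e_k$, and let $J=[s-1,s+1]$. By convexity, $d(c_0(t),e_k)\ge R_k-3\eps_k$ on $J$. Move each of the points $c_0(s\pm1)$ a distance $\frac12$ towards $e_k$, and let $\sigma_k\colon J\to X$ be the constant speed geodesic joining the new points. Then $d(\sigma_k(t),c_0(t))\le\frac12$ and $d(\sigma_k(t),e_k)\le R_k+3\eps_k-\frac12$ on $J$. So the sets $\sigma_k(J)$ and $c_0(J)$ are at distance at least $\frac12-6\eps_k$.

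A limit $\sigma$ of the $\sigma_k$ satisfies $d(\sigma(t),c_0(t))=\frac12$ on $J$, and $\sigma(J)$ is disjoint from $c_0(J)$. But Lemma \ref{l.strip} gives $\sigma(t)=c_0(t\pm\frac12)$, a contradiction.
\end{proof}

The \emph{core} of $B$ is the open set $W$ of geodesics $c\in B$ with $d(c(t),c_0(t))<\eps$ for $|t|\le11$. An element $g\in\Gamma\setminus\{1\}$ is a \emph{return} if some $c\in W\cap gW$ reaches the foot of $gp$ at a time $T>0$. We call $(c,T)$ a \emph{witness} for $g$. The bound on the injectivity radius forces $T>100$. Let $\Gamma_B$ be the semigroup generated by the returns.

\begin{lem}\label{l.chain}
Let $g_1,\dots,g_m$ be returns with witnesses $(c_j,T_j)$. Put $G_0=1$ and $G_j=g_1\cdots g_j$. Suppose that $d(p^-,e)\le1$ and $d(G_mp^+,e)\le1$. Then the other $2m$ points $G_jp^\pm$ are at distance less than $1$ from $e$. With one of its two orientations, $e$ belongs to every $G_jB$ and follows every $G_{j-1}c_j$ on $[-10,T_j+10]$.
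\end{lem}
\begin{proof}
Let $R$ be the largest distance from $e$ to one of the $2m$ points, and suppose $R\ge1$. This distance is attained at $G_{j-1}p^+$ or $G_jp^-$ for some $1\le j\le m$. At times $-10$ and $T_j+10$, the geodesic $G_{j-1}c_j$ is within $\eps$ of $G_{j-1}p^-$ and $G_jp^+$. By convexity it is within $R+\eps$ of $e$ between these times. Lemma \ref{l.strict} now shows that $G_{j-1}p^+$ and $G_jp^-$ are both at distance less than $R$ from $e$, a contradiction.

Consequently each $G_{j-1}c_j$ is within $1+\eps$ of $e$ on $[-10,T_j+10]$. The orientation with which $e$ follows it is the one that puts $e$ in $G_{j-1}B$, and also the one that puts $e$ in $G_jB$. So the same orientation works for all $j$.
\end{proof}

\subsection{The action on homology}

Let
\[
U=\{e\in B\cap\widetilde V:d(p^+,e)<1\},\qquad H=\widetilde H_*(U^+;\ZZ/2),
\]
where $U^+$ is the one-point compactification. The space $U^+$ is the quotient of a pair of compact semianalytic sets. Hence \emph{$H$ is a finite vector space}.

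Suppose that $U_1,U_2$ are locally compact subsets of $\GGG$, and that $U_1\cap U_2$ is open in $U_1$ and closed in $U_2$. Then there is a continuous pointed map $U_1^+\to U_2^+$ that is the identity on $U_1\cap U_2$ and sends everything else to $\infty$. We call it the \emph{collapse map}.

For $g\in\Gamma_B$, Lemma \ref{l.chain} gives
\[
U\cap gU=\{e\in U:d(gp^+,e)<1\}=\{e\in gU:d(p^-,e)\le1\}.
\]
So the collapse map $U^+\to(gU)^+$ is defined. Its composition with $g^{-1}$ induces a linear map $A_g\colon H\to H$. The same lemma shows that $U\cap gg'U\subset gU$. Therefore
\begin{equation}\label{e.rep}
A_{gg'}=A_{g'}A_g,\qquad\text{and}\qquad A_g\ne0\ \Longrightarrow\ U\cap gU\ne\emptyset.
\end{equation}

The set $V$ may be badly singular inside the box. Nevertheless, typical orbit segments act nontrivially.

\begin{prop}\label{p.nonzero}
Let $v\in S$ be forward and backward recurrent, with $Q_v$ nondegenerate. If a lift of the geodesic $\gamma_v$ is a witness for a return $g$, then $A_g\ne0$.
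\end{prop}
\begin{proof}
Let $(c,T)$ be the witness and $u$ the positive index of $Q_v$. We construct a map of the $u$-sphere of odd degree that factors through the collapse map $U^+\to(gU)^+$.

For $w\in T^1X$ and $e\in\GGG$ put
\[
h_w(e)=\frac12\,\frac d{dt}\Big|_{t=0}d(\gamma_w(t),e)^2.
\]
If $w$ lies over $S$, then the restriction of $h_w$ to $\widetilde S$ has a critical point at $\gamma_w$, with value $0$ and quadratic part $Q_w$. By the Morse lemma with parameters there is $\rho>0$ with the following property. For every $w$ lying over a small neighborhood of $v$ in $S$, the set $\widetilde V$ has smooth coordinates $(y,z)$ centered at $\gamma_w$, with $y\in\RR^u$, in which
\[
h_w=|y|^2-|z|^2.
\]
These coordinates are defined on a neighborhood of $\{|y|,|z|\le2\rho\}$, and all geodesics in that neighborhood pass within distance $1$ of $\gamma_w(0)$.

By recurrence, we have such coordinates $(y_\pm,z_\pm)$ for $w=\dot c(t_\pm)$, where $t_-<-11$ and $t_+>T+11$ can be taken as far out as we like while $\rho$ stays fixed. Write $h_\pm$ for the corresponding functions, and set
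\[
\mathbb D=\{|y_-|<\rho,\ z_-=0\},\qquad\mathbb B=\{|y_+|<\rho,\ |z_+|\le2\rho\}.
\]
For $e\in\GGG$ write $D(t)=d(c(t),e)$. Convexity of $D^2$ gives
\begin{equation}\label{e.slopes}
h_-(e)\le h_+(e),\qquad D(t)^2\ge2h_\pm(e)(t-t_\pm).
\end{equation}

\emph{The collapse map $\mathbb D^+\to U^+$ is defined.} On the boundary sphere of $\mathbb D$ we have $h_-=\rho^2$. By \eqref{e.slopes}, this sphere misses $B$ if $t_-$ is negative enough. So $\mathbb D\cap U$ is closed in $U$. If $e\in\mathbb D\cap U$, then $D$ is nondecreasing after time $t_-$ and $D(10)\le1+\eps$. Lemma \ref{l.strict} gives $d(p^-,e)<1$. So $\mathbb D\cap U$ is open in $\mathbb D$.

\emph{The collapse map $(gU)^+\to\mathbb B^+$ is defined.} On the face $|z_+|=2\rho$ of $\mathbb B$ we have $h_+\le-3\rho^2$. By \eqref{e.slopes}, this face misses $gB$ if $t_+$ is large enough. So $gU\cap\mathbb B$ is open in $gU$. If $e\in gB\cap\mathbb B$, then $D\le1+\eps$ on $[T-10,t_+]$, and Lemma \ref{l.strict} gives $d(gp^+,e)<1$. So $gU\cap\mathbb B=gB\cap\mathbb B$ is closed in $\mathbb B$.

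The projection $y_+\colon\mathbb B\to\{|y|<\rho\}$ is proper. We thus obtain a continuous map of $u$-spheres
\[
\mathbb D^+\to U^+\to(gU)^+\to\mathbb B^+\to\{|y|<\rho\}^+.
\]
It sends $e\in\mathbb D\cap U\cap gU\cap\mathbb B$ to $y_+(e)$, and all other points to $\infty$. On this intersection, which is a neighborhood of $c$ in $\mathbb D$, we have
\[
|y_+(e)|^2\ge h_+(e)\ge h_-(e)=|y_-(e)|^2.
\]
So $c$ is the only preimage of $0$, and the map is a local diffeomorphism at $c$. Its degree is therefore odd. (If $u=0$, it is the identity of the $0$-sphere.) Hence $A_g\ne0$.
\end{proof}

We also have a closing lemma inside $V$.

\begin{lem}\label{l.closing}
Let $g\in\Gamma_B$, and suppose that $A_g$ is not nilpotent. Then the compact sets $g^{-j}B\cap g^jB$ decrease to a single geodesic. It is an axis of $g$, belongs to $\widetilde V$, and lies in no flat plane.
\end{lem}
\begin{proof}
The sets decrease by Lemma \ref{l.chain} and meet $\widetilde V$ by \eqref{e.rep}. So their intersection contains some $e\in\widetilde V$.

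Write $g$ as a product of returns and repeat this factorization periodically. This gives a bi-infinite chain of points $G_jp^\pm$, all within distance $1$ of $e$. If $e$ lay in a flat plane, we could take a parallel line $e'$ at distance $5$. The supremum $R_0$ of the distances from $e'$ to the points of the chain would lie in $[4,6]$. Each witness would be within $R_0+\eps$ of $e'$, and Lemma \ref{l.strict} with $R=R_0-\eps$ would make all the distances less than $R_0-\eps$. This is impossible.

Any geodesic in the intersection is parallel to $e$, so it equals $e$ by Lemma \ref{l.strip}. The intersection is $g$-invariant, hence $e$ is an axis.
\end{proof}

\subsection{Labels}\label{s.labels}

Let $\Sigma\subset T^1M$ be the projection of $\{\dot c(0):c\in W\}$, and let $O_B$ be the open set of vectors whose orbits meet $\Sigma$. Each $x\in\Sigma$ comes from a unique $c\in W$. If $x$ and $f_tx$ lie in $\Sigma$, with $t>0$, then $(c,t)$ is a witness for a unique return $g(x,t)$. We put $g(x,0)=1$. At three successive times of visit we have $g(x,t+s)=g(x,t)g(f_tx,s)$.

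If the backward orbit of $x\in\Sigma$ meets $\Sigma$ infinitely often, define
\[
I(x)=\bigcap\{\im A_{g(f_{-t}x,t)}:t>0,\ f_{-t}x\in\Sigma\}\subset H.
\]
The images decrease with $t$, so they are eventually equal to $I(x)$. It follows that
\begin{equation}\label{e.equiv}
A_{g(x,t)}I(x)=I(f_tx)\quad\text{whenever $t>0$ and }f_tx\in\Sigma.
\end{equation}

\begin{defn}
A \emph{label} is a triple $\tau=(i,B,I)$, where $i$ indexes a stratum, $B$ is a box, and $I$ is a nonzero subspace of the space $H$ built from $V_i$ and $B$. A non-flat ergodic measure $\mu$ \emph{has label $\tau$} if $\mu(S_i)=1$ and almost every orbit contains a point $x\in\Sigma$ with $I(x)=I$.
\end{defn}

A measure can have many labels, but only finitely many labels use a given box. For a label $\tau$, consider the semigroup
\[
\Gamma_\tau=\{g\in\Gamma_B:A_gI=I\}.
\]
Let $\Lambda_\tau\subset Z$ be the closure of the union of the closed orbits that Lemma \ref{l.closing} assigns to the elements of $\Gamma_\tau$.

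Suppose that $\mu$ has label $\tau$. Choose a compact set $K\subset S_i\setminus\Flat$ with $\mu(K)>0$, and put $\theta=\mu(K)/2$. Let $\Sigma_\mu$ be the set of $x\in\Sigma\cap\supp\mu$ such that $I(x)=I$ and
\begin{equation}\label{e.good}
\ell(0,t)\ge\theta t-C_0\quad\text{and}\quad\ell(-t,0)\ge\theta t-C_0\qquad\text{for all }t\ge0.
\end{equation}
By the ergodic theorem we can choose $C_0$ so that almost every orbit meets $\Sigma_\mu$. It then does so at arbitrarily large positive and negative times. A \emph{$\mu$-piece} is an orbit segment with both endpoints in $\Sigma_\mu$. It is good in the sense of \S\ref{s.bowen}. By \eqref{e.equiv}, its group element lies in $\Gamma_\tau$, or equals $1$ if the piece has length zero.

\begin{prop}\label{p.labels}
Let $\mu$ and $\nu$ be non-flat ergodic measures on $Z$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\supp\mu$ meets $O_B$, then $\mu$ has a label with box $B$.
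\item If $\supp\mu=\supp\nu$, then $\mu$ and $\nu$ have a label in common.
\item If $\mu$ has label $\tau$, then $\supp\mu\subset\Lambda_\tau$.
\end{enumerate}
\end{prop}
\begin{proof}
(a) Almost every orbit meets $\Sigma$ infinitely often in both directions. By Lemma \ref{l.nondeg} and Proposition \ref{p.nonzero}, $I(x)\ne0$ at each visit. Since $H$ is finite, some nonzero subspace occurs on a set of orbits of positive measure, hence of full measure.

(b) The measures live on the same stratum $S_i$. Choose $B$ such that $O_B$ meets their support. Among the subspaces $I$ for which $(i,B,I)$ is a label of $\mu$ or of $\nu$, take a minimal one. We may assume that it gives a label of $\mu$. Then $I=\im A_g$ for a return $g$ with a witness in the support. Being a witness for $g$ is an open condition. So $\nu$-almost every orbit has a visit $y\in\Sigma$ with $0\ne I(y)\subset\im A_g$. Thus a subspace of $I$ gives a label of $\nu$, and by minimality it is $I$ itself.

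(c) Let $v$ be typical. It lies on $\mu$-pieces whose endpoints are both arbitrarily far from $v$ in time. By Lemmas \ref{l.closing} and \ref{l.chain}, the axis of the group element of such a piece lies in $\widetilde V_i$ and follows the piece. Now \eqref{e.exp} shows that $v\in\Lambda_\tau$.
\end{proof}

\section{Pressure estimates}\label{s.pressure}

The goal of this section is the following result.

\begin{thm}\label{t.label}
Let $\ph$ be admissible and let $\tau$ be a label. At most one non-flat ergodic equilibrium state on $Z$ has label $\tau$. If there is one, its support is $\Lambda_\tau$.
\end{thm}

Subtracting a constant from $\ph$, we assume that $P(Z,\ph)=0$.

\subsection{Outline of proof}

We cut pieces of random length, of order $k$, from an equilibrium state. Randomizing the length adds about $\log k$ to the free energy of a piece (\S\ref{s.pieces}). Pieces with the same label can be glued inside $V_i$, at a bounded cost per piece in the integral of $\ph$. If the gluing times can be read off from the resulting geodesic, the gain survives and makes the pressure positive (\S\ref{s.gluing}). In \S\ref{s.finish} we show that the times can indeed be read off if either conclusion of Theorem \ref{t.label} fails.

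\subsection{Random pieces}\label{s.pieces}

Let $\mu$ have label $\tau$, and let $\sigma(v)=\min\{t\ge0:f_tv\in\Sigma_\mu\}$. For $t>0$, consider the $\mu$-piece on the orbit of $v$ between the times $\sigma(v)$ and $t+\sigma(f_tv)$. Write $L_t(v)$ for its length, $\mathbf g_t(v)$ for its group element, and $\Phi_t(v)$ for the integral of $\ph$ along it. It is important that the next lemma has no error term.

\begin{lem}\label{l.exact}
With respect to $\mu$, we have $\EE L_t=t$, $\EE\Phi_t=t\int\ph\,d\mu$, and $\HH(\mathbf g_t)\ge th_\mu$.
\end{lem}
\begin{proof}
The Birkhoff sums of the nonnegative function $L_t$ under $f_t$ are
\[
L_{jt}=jt+\sigma\circ f_{jt}-\sigma,
\]
so $L_{jt}/j\to t$ in measure. The ergodic theorem gives $\EE L_t=t$. Then $\Phi_t$ is integrable, and the same argument gives its mean.

Since $\mathbf g$ is a cocycle, $\HH(\mathbf g_{jt})\le j\HH(\mathbf g_t)$. It is therefore enough to show that $\liminf_{T\to\infty}\HH(\mathbf g_T)/T\ge h_\mu$. Fix a small $\eta>0$, take $\delta$ from the Brin--Katok theorem, and choose $R$ with $\mu(\sigma>R)<\eta$. Let $F_T$ be the part of the Brin--Katok set on which $\sigma\le R$ and $\sigma\circ f_T\le R$. Then $\mu(F_T)\ge1-3\eta$.

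If $v\in F_T$ and $\mathbf g_T(v)=g$, then a lift of $\gamma_v|_{[0,T+1]}$ starts within $R+2$ of $p$ and ends within $R+2$ of $gp$. Cover these two balls by small balls. By convexity of distance, $F_T\cap\{\mathbf g_T=g\}$ is covered by at most $C(R,\delta)$ Bowen balls $B_T(\cdot,\delta)$ with centers in $F_T$. For large $T$ its measure is thus at most $Ce^{-T(h_\mu-\eta)}$. Conditioning on $F_T$ gives $\HH(\mathbf g_T)\ge\mu(F_T)\,T(h_\mu-\eta)-C$. Let $T\to\infty$ and then $\eta\to0$.
\end{proof}

For $k\in\mathbb N$, a \emph{random $\mu$-piece at scale $k$} is obtained as follows. Choose $v$ with law $\mu$ and, independently, an integer $t$ uniformly from $[10k,11k)$. Then take the piece defined above. Write $L,\mathbf g,\Phi$ for its data. We have $\EE L\le11k$, and
\begin{equation}\label{e.length}
\PP(9k\le L\le12k)\to1\quad\text{as }k\to\infty.
\end{equation}

\begin{lem}\label{l.gain}
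If $\mu$ is an equilibrium state on $Z$, then $\HH(\mathbf g)+\EE\Phi\ge(1-o(1))\log k$ as $k\to\infty$.
\end{lem}
\begin{proof}
We have $|d(p,\mathbf gp)-t|\le\sigma(v)+\sigma(f_tv)+1$, and the right side is tight as $k\to\infty$. By Lemma \ref{l.fano}, $\HH(t\mid\mathbf g)=o(\log k)$. Hence
\[
\HH(\mathbf g)=\HH(\mathbf g\mid t)+\HH(t)-\HH(t\mid\mathbf g)\ge h_\mu\EE t+(1-o(1))\log k,
\]
where we used Lemma \ref{l.exact}. That lemma also gives $\EE\Phi=\EE t\int\ph\,d\mu$, which equals $-h_\mu\EE t$.
\end{proof}

\subsection{Gluing}\label{s.gluing}

By \eqref{e.rep}, we can choose once and for all a geodesic $c_g\in U\cap gU$ for each $g\in\Gamma_\tau\cup\{1\}$. Let $T_g$ be the time at which $c_g$ reaches the foot of $gp$, and put $\Psi_g=\int_0^{T_g}\ph(\dot c_g(t))\,dt$.

Consider the elements $g$ with $T_g\in[T,T+1)$. Their vectors $\dot c_g(0)$ project to a $(T,1)$-separated subset of $Z$. Indeed, if the projections of $c_g$ and $c_{g'}$ stayed within distance $1$, so would the lifts, and we would get $d(gp,g'p)\le5$, so that $g=g'$. Since $P(Z,\ph)=0$, the sum $\sum_g\exp(\Psi_g-\eta T_g)$ is finite for every $\eta>0$. By Jensen's inequality there is $C_\eta$ such that
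\begin{equation}\label{e.gibbs}
\HH(G)+\EE\Psi_G\le\eta\,\EE T_G+C_\eta
\end{equation}
for every random element $G$ of $\Gamma_\tau\cup\{1\}$ with $\EE T_G<\infty$.

For each scale $k$, let $g_1,g_2,\dots$ be independent random elements of $\Gamma_\tau\cup\{1\}$, and put $G_j=g_1\cdots g_j$. Given $m$, let $c=c_{G_m}$. By Lemma \ref{l.chain}, $c\in G_jB$ for all $j\le m$, although $c$ depends only on the product $G_m$. Let $s_j$ be the time at which $c$ reaches the foot of $G_jp$. Then $s_j$ is nondecreasing in $j$, and $d(c(s_j),G_jp)\le1$.

\begin{lem}\label{l.decode}
Suppose that the following hold, uniformly in $m$ and $j$, with $C$ independent of $k$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\EE(s_j-s_{j-1})\le Ck$.
\item For $j<m$ there is a function $\hat s_j$ of $(G_m,G_{j-1})$ such that $\PP(|s_j-\hat s_j|>C)\to0$ as $k\to\infty$.
\end{enumerate}
Then
\[
\limsup_{m\to\infty}\frac1m\Big(\sum_{j=1}^m\HH(g_j)+\EE\Psi_{G_m}\Big)\le o(\log k).
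\]
\end{lem}
\begin{proof}
The pair $(G_m,G_{j-1})$ determines $c$ and $s_{j-1}$. The points of $\Gamma p$ are more than $200$ apart, so this pair and the integer $\lfloor s_j-s_{j-1}\rfloor$ determine $g_j$. By Lemma \ref{l.fano}, $\HH(g_j\mid G_m,G_{j-1})=o(\log k)$ uniformly for $j<m$. This entropy vanishes for $j=m$. By independence and the chain rule,
\[
\sum_{j=1}^m\HH(g_j)=\HH(g_1,\dots,g_m)\le\HH(G_m)+m\cdot o(\log k).
\]
Now apply \eqref{e.gibbs}, noting that $\EE T_{G_m}\le Ckm$. Divide by $m$, let $m\to\infty$, and then let $\eta\to0$.
\end{proof}

Suppose that $g_j$ is the group element of a $\mu$-piece with data $L,\Phi$. The geodesic $c$ lies in $\widetilde V_i$, and by Lemma \ref{l.chain} it follows a lift of the piece. So Proposition \ref{p.bowen} applies. The time origin provided there is within a bounded distance of $s_{j-1}$. In particular
\begin{equation}\label{e.cost}
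|s_j-s_{j-1}-L|\le C,\qquad\Big|\int_{s_{j-1}}^{s_j}\ph(\dot c(t))\,dt-\Phi\Big|\le C,
\end{equation}
with $C$ independent of $k,m,j$. For a piece of length zero these bounds are trivial.

\subsection{Proof of Theorem \ref{t.label}}\label{s.finish}

\emph{Uniqueness.} Suppose that $\mu\ne\nu$ are ergodic equilibrium states on $Z$ with label $\tau$. Choose a Lipschitz function $\psi$ with $\int\psi\,d\mu=2$ and $\int\psi\,d\nu=-2$. In the definition of $\Sigma_\mu$, we may add to \eqref{e.good} the conditions
\[
\int_0^t\psi(f_sx)\,ds\ge t-C_0,\qquad\int_{-t}^0\psi(f_sx)\,ds\ge t-C_0\qquad\text{for all }t\ge0,
\]
after increasing $C_0$. We add the same conditions for $-\psi$ to the definition of $\Sigma_\nu$.

Let $g_j$ come from a random $\mu$-piece at scale $k$ when $j$ is odd, and from a random $\nu$-piece when $j$ is even. Hypothesis (i) of Lemma \ref{l.decode} follows from \eqref{e.cost}. To check (ii) for odd $j$, let $\hat s_j$ be the first point at which
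\[
F(s)=\int_{s_{j-1}}^s\psi(\dot c(t))\,dt
\]
attains its maximum over $[s_{j-1},s_{j-1}+15k]$. By \eqref{e.length} and \eqref{e.cost}, with probability tending to $1$ this interval contains $s_j$ and ends before $s_{j+1}$. The added conditions, together with \eqref{e.bowen} for $\psi$, give
\[
F(s)\le F(s_j)-|s-s_j|+C\qquad\text{for }s\in[s_{j-1},s_{j+1}].
\]
On this event, therefore, $|\hat s_j-s_j|\le C$. For even $j$ use $-\psi$.

So Lemma \ref{l.decode} applies. On the other hand, Lemma \ref{l.gain} and \eqref{e.cost} show that the $\limsup$ in its conclusion is at least $(1-o(1))\log k$. This is a contradiction for large $k$.

\emph{Support.} Let $\mu$ be an ergodic equilibrium state on $Z$ with label $\tau$. By Proposition \ref{p.labels}, $\supp\mu\subset\Lambda_\tau$. Suppose that the inclusion is strict. Then the closed orbit of some $g_*\in\Gamma_\tau$ is at distance $2\delta>0$ from $\supp\mu$. By Lemma \ref{l.closing}, there is $l\ge1$ with the following property: for every geodesic in $B\cap g_*^{2l}B$, the tangent vector at the foot of $g_*^lp$ projects to within $\delta$ of this closed orbit.

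Let $g_j$ come from a random $\mu$-piece at scale $k$ when $j$ is odd, and let $g_j=g_*^{2l}$ when $j$ is even. For even $j$ the difference $s_j-s_{j-1}$ is bounded independently of $k$. Hence (i) holds, and for even $j$ we can take $\hat s_j=s_{j-1}$ in (ii).

Let $j<m$ be odd. By \eqref{e.exp} there is $R$, independent of $k$, such that $\dot c(s)$ projects to within distance less than $\delta$ of $\supp\mu$ for $s\in[s_{j-1}+R,s_j-R]$. At some time in $[s_j,s_{j+1}]$ this distance is at least $\delta$. Let $\hat s_j$ be the first time $s\ge s_{j-1}+R$ at which the distance is at least $\delta$, and put $\hat s_j=s_{j-1}$ if there is none. When $s_j-s_{j-1}>2R$ we have $\hat s_j\in[s_j-R,s_{j+1}]$. This happens with probability tending to $1$, so (ii) holds.

Each even factor contributes a bounded amount to $\Psi_{G_m}$. By Lemma \ref{l.gain} and \eqref{e.cost}, the $\limsup$ in Lemma \ref{l.decode} is at least $(\frac12-o(1))\log k$. This is again a contradiction. \qed

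\section{Proof of Theorems \ref{t.hyp}, \ref{t.main}, \ref{t.gap} and \ref{t.sing}}\label{s.proofs}

\begin{proof}[Proof of Theorem \ref{t.main}]
Part (a) follows from Proposition \ref{p.labels}(b) and Theorem \ref{t.label}.

Every vector outside $\Flat$ lies in $O_B$ for the box defined by a lift of its own geodesic. So each non-flat ergodic equilibrium state has some label $\tau$, and its support is $\Lambda_\tau$. With Lemma \ref{l.closing}, this proves (c).

For (b), cover the compact set $T^1M\setminus O$ by finitely many sets $O_B$. If the support of a non-flat ergodic equilibrium state is not contained in $O$, then the state has a label $\tau$ that uses one of these boxes. There are finitely many such labels, and the sets $\Lambda_\tau$ do not depend on the potential. Countability follows by letting $O$ shrink to $\Flat$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.hyp}]
Here $\Flat=\emptyset$. Apply Theorem \ref{t.main} with $Z=T^1M$ and $O=\emptyset$.
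\end{proof}

\begin{proof}[Proof of Theorem \ref{t.gap}]
If $P(\Flat,\ph)<P(\ph)$, every ergodic equilibrium state is non-flat. Suppose that there is an infinite sequence of distinct ones. By Theorem \ref{t.main}(a) and (b), their supports eventually lie in any given neighborhood of $\Flat$. A weak$^*$ limit point is then an equilibrium state carried by $\Flat$, contrary to the gap.

If $\Flat$ is isolated, choose an open set $O\supset\Flat$ that contains no other complete orbit. No member of $\LLL(Z)$ lies in $O$. So $\LLL(Z)$ is finite for every $Z$, and its cardinality bounds the number of non-flat ergodic equilibrium states on $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.sing}]
Apply the last paragraph with $Z=\Sing$ and $\ph=0$. If $\Sing$ has zero entropy, every invariant measure on it has maximal entropy. There are then finitely many non-flat ergodic measures on $\Sing$, and in particular finitely many closed orbits in $\Sing\setminus\Flat$. By Theorem \ref{t.main}(c), these orbits carry every non-flat ergodic measure on $\Sing$. The ergodic decomposition extends this to all non-flat invariant measures.
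\end{proof}

\section{Examples}\label{s.examples}

\subsection{Many equilibrium states with positive entropy}

Let $n\ge3$ and $l\ge1$. By passing to cyclic covers of Millson's examples \cite{Mil}, we find a closed hyperbolic $n$-manifold with $l$ disjoint two-sided closed totally geodesic hypersurfaces. Let $Y$ be their union. On a collar of $Y$ the metric is $ds^2+\cosh^2(s)\,g_Y$.

Replace $\cosh$ by a positive even smooth function $w$. We require that $w=\cosh$ near the ends of the collar, that $w''>0$ for $s\ne0$, and that $w(s)=a+bs^4$ near $0$, with $a,b>0$. On the collar, the sectional curvatures of the new metric $g_1$ lie between $-w''/w$ and $-(1+w'^2)/w^2$. They are thus everywhere at most $-c\,d(\cdot,Y)^2$, for some $c>0$.

To make the metric analytic, take an analytic function $\chi\ge0$ that vanishes exactly on $Y$, and to second order there. Since $g_1$ is analytic near $Y$, Cartan's Theorem B lets us write $g_1=g_2+\chi^3h$, with $g_2$ analytic and $h$ smooth. Replace $h$ by a $C^2$-close analytic tensor. The curvature changes by a small multiple of $d(\cdot,Y)^4$, so it remains negative off $Y$. The hypersurface $Y$ remains totally geodesic, with zero curvature on the planes containing its normal. Hence $\Sing=T^1Y$.

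The Lyapunov exponents normal to $T^1Y$ vanish. By Pesin's formula and Ruelle's inequality, the Liouville measure of each component of $Y$ is an equilibrium state for $\ph^u$. These $l$ states are ergodic and have positive entropy. So the number $N$ in Theorem \ref{t.hyp} can be arbitrarily large in each dimension $n\ge3$.

\subsection{Flat planes, and a question}

Measures on $\Flat$ have to be excluded from Theorem \ref{t.main}. If $M$ is the product of a hyperbolic surface and a circle, each horizontal copy of the surface carries an ergodic measure of maximal entropy.

The set $\Flat$ is isolated whenever it equals $T^1Y$ for a closed embedded totally geodesic submanifold $Y$, possibly disconnected. Indeed, a geodesic that stays in a thin tubular neighborhood of $Y$ lifts to a geodesic at constant distance from a component of the preimage of $Y$. Either it lies in that component, or it bounds a flat strip with its projection. In both cases it belongs to $\Flat$.

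We do not know whether $\LLL(Z)$ is finite for every analytic $M$. By Theorem \ref{t.main}, finiteness could fail only through a sequence of supports converging into $\Flat$.

\begin{thebibliography}{99}

\bibitem{Bal} W.~Ballmann, \emph{Lectures on spaces of nonpositive curvature}, DMV Seminar 25, Birkh\"auser, 1995.

\bibitem{BS} V.~Bangert and V.~Schroeder, \emph{Existence of flat tori in analytic manifolds of nonpositive curvature}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{24} (1991), 605--634.

\bibitem{BH} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{BK} M.~Brin and A.~Katok, \emph{On local entropy}, Geometric dynamics, Lecture Notes in Math. 1007, Springer, 1983, 30--38.

\bibitem{BBFS} K.~Burns, J.~Buzzi, T.~Fisher, and N.~Sawyer, \emph{Phase transitions for the geodesic flow of a rank one surface with nonpositive curvature}, Dyn. Syst. \textbf{36} (2021).

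\bibitem{BCFT} K.~Burns, V.~Climenhaga, T.~Fisher, and D.~J. Thompson, \emph{Unique equilibrium states for geodesic flows in nonpositive curvature}, Geom. Funct. Anal. \textbf{28} (2018), 1209--1259.

\bibitem{CT} V.~Climenhaga and D.~J. Thompson, \emph{Unique equilibrium states for flows and homeomorphisms with non-uniform structure}, Adv. Math. \textbf{303} (2016), 745--799.

\bibitem{Con} C.~Conley, \emph{Isolated invariant sets and the Morse index}, CBMS Regional Conference Series 38, Amer. Math. Soc., 1978.

\bibitem{DOP} F.~Dal'bo, J.-P. Otal, and M.~Peign\'e, \emph{S\'eries de Poincar\'e des groupes g\'eom\'etriquement finis}, Israel J. Math. \textbf{118} (2000), 109--124.

\bibitem{Fri} J.~Frisch, \emph{Points de platitude d'un morphisme d'espaces analytiques complexes}, Invent. Math. \textbf{4} (1967), 118--138.

\bibitem{Gra} H.~Grauert, \emph{On Levi's problem and the imbedding of real-analytic manifolds}, Ann. of Math. (2) \textbf{68} (1958), 460--472.

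\bibitem{Kn} G.~Knieper, \emph{The uniqueness of the measure of maximal entropy for geodesic flows on rank 1 manifolds}, Ann. of Math. (2) \textbf{148} (1998), 291--314.

\bibitem{Lew} J.~Lewowicz, \emph{Lyapunov functions and topological stability}, J. Differential Equations \textbf{38} (1980), 192--209.

\bibitem{LP} Y.~Lima and M.~Poletti, \emph{Homoclinic classes of geodesic flows on rank 1 manifolds}, Proc. Amer. Math. Soc. \textbf{153} (2025).

\bibitem{LL} F.~Liu and X.~Liu, \emph{The ergodicity of geodesic flows on rank one manifolds of nonpositive curvature}, arXiv:2609.12381.

\bibitem{Loj} S.~\L ojasiewicz, \emph{Triangulation of semi-analytic sets}, Ann. Scuola Norm. Sup. Pisa (3) \textbf{18} (1964), 449--474.

\bibitem{Mil} J.~Millson, \emph{On the first Betti number of a constant negatively curved manifold}, Ann. of Math. (2) \textbf{104} (1976), 235--247.

\bibitem{Szy} A.~Szymczak, \emph{The Conley index and symbolic dynamics}, Topology \textbf{35} (1996), 287--299.

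\bibitem{Wei} B.~Weiss, \emph{Subshifts of finite type and sofic systems}, Monatsh. Math. \textbf{77} (1973), 462--474.

\bibitem{Whi} H.~Whitney, \emph{Elementary structure of real algebraic varieties}, Ann. of Math. (2) \textbf{66} (1957), 545--556.

\end{thebibliography}
\end{document}
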